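\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title{Failure of the Schr\"odinger conjecture\\ for a class of decaying potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct discrete Schr\"odinger operators with decaying potentials whose spectrum on $[-2,2]$ is purely absolutely continuous, although at almost every energy there all generalized eigenfunctions are unbounded. The potential can be kept below any prescribed nonincreasing sequence that is not square summable. The construction also gives a weight, positive almost everywhere on an interval, whose orthonormal polynomials are unbounded almost everywhere.
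\end{abstract}

\section{Introduction}

Let $\mu$ be a probability measure on $\bbR$ with compact and infinite support, let $w$ be the density of its absolutely continuous part, and let $\{p_n\}_{n=0}^\infty$ be its orthonormal polynomials. The sequence $u_0=0$, $u_n=p_{n-1}(x)$ solves
\begin{equation}\label{eq}
a_nu_{n+1}+b_nu_n+a_{n-1}u_{n-1}=xu_n,\qquad n\ge1,
\end{equation}
where $a_0=1$ and $a_n>0$, $b_n\in\bbR$ are the Jacobi parameters of $\mu$. Any two bounded sequences of this kind come from exactly one such measure. When $a_n\equiv1$, \eqref{eq} is the discrete Schr\"odinger equation with potential $b$.

The \emph{Schr\"odinger conjecture} asserts that all solutions of \eqref{eq} are bounded for Lebesgue almost every $x$ with $w(x)>0$ (see \cite{MMG}, and \cite{BJLP} for a review). Maslov, Molchanov and Gordon \cite{MMG} gave a counterexample on the real line with an unbounded potential. Avila \cite{Av} then disproved the conjecture for bounded potentials. His examples are ergodic, so they do not decay. As he points out, one advantage of the ergodic setting is that there is no need to economize on the potential.

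Much of the interest in the conjecture comes from decaying potentials. If $b_n=O(n^{-\gamma})$ with $\gamma>1/2$, then all solutions are bounded for almost every $x\in(-2,2)$, by the work of Christ, Kiselev and Remling \cite{CK1,CKR,Re}. For potentials in $L^p$, $p<2$, see \cite{CK2}. If $b\in\ell^2$, then $w>0$ almost everywhere on $(-2,2)$ \cite{DK}, and the conjecture becomes a nonlinear version of Carleson's theorem \cite{Av,MTT}. There has been recent progress on the analogous problem in neighboring settings. Denisov \cite{De} showed that pointwise asymptotics can fail in the Szeg\H{o} class on the circle, through divergence of the phase, and Poltoratski \cite{Po} proved maximal estimates for a class of Dirac systems.

Outside $\ell^2$, sparse or random potentials can produce unbounded solutions, but the standard examples have no absolutely continuous spectrum \cite{KLS,Pe}. They therefore say nothing about the conjecture. As far as we know, it has remained open whether the conjecture holds for all potentials in $\ell^p$ with a given $p>2$, and even whether it holds for all potentials tending to zero. We show that it fails at every monotone rate of decay short of square summability.

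\begin{theorem}\label{main}
Let $\{m_n\}_{n=1}^\infty$ be positive and nonincreasing, with $\sum_n m_n^2=\infty$. There are Jacobi parameters with $a_n\equiv1$, $|b_n|\le m_n$ and $b_n\to0$ such that
\begin{enumerate}
\item[\rm(i)] $\mu$ is purely absolutely continuous on $[-2,2]$, and $w>0$ almost everywhere on this interval;
\item[\rm(ii)] for almost every $x\in[-2,2]$, every nonzero solution of \eqref{eq} is unbounded.
\end{enumerate}
\end{theorem}

\begin{remark*}
We prove nothing about $b\in\ell^2$. The theorem shows that this hypothesis in the nonlinear Carleson problem cannot be relaxed to any other monotone majorant, even if one assumes (i) in addition.
\end{remark*}

\begin{corollary}
The Schr\"odinger conjecture holds for all potentials with $b_n=O(n^{-\gamma})$ if and only if $\gamma>1/2$. It fails for a potential that belongs to $\ell^p$ for every $p>2$.
\end{corollary}

\begin{proof}
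The case $\gamma>1/2$ was recalled above. For the rest, take $m_n=(n\log(n+1))^{-1/2}$ in Theorem \ref{main}.
\end{proof}

The measures in Theorem \ref{main} may have isolated mass points outside $[-2,2]$. By letting $a_n$ vary we can remove them.

\begin{theorem}\label{weight}
There is an integrable weight $w$ on $[-2,2]$, positive almost everywhere, whose orthonormal polynomials satisfy $\sup_n|p_n(x)|=\infty$ for almost every $x\in[-2,2]$.
\end{theorem}

For comparison, Rakhmanov's solution of Steklov's problem \cite{Ra} gives unboundedness at a prescribed point, for a weight bounded away from zero.

Our plan comes from Breuer's construction \cite{Br} of singular measures with sine kernel asymptotics, which builds on Pearson's sparse potentials \cite{Pe}. There, each new bump is inserted only after the system formed by the earlier ones has reached its asymptotic regime, and variation of parameters shows that a small bump changes little. One feature of the free operator survives, while the accumulated effect of the bumps destroys another. In \cite{Br} the sine kernel survives and absolute continuity is lost. Here absolute continuity survives and boundedness is lost.

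We run this induction with the earlier bumps repeated periodically during each wait (Lemma \ref{product}). The effect of the bumps is then described by a random walk with approximately Cauchy steps. The endpoint of the walk controls how much the finished block reflects, and the total variation controls how large solutions become inside it. The first is small and the second is large. This source of growth, in which contributions from near band edges add coherently at rare, energy dependent times, was found by Avila \cite{Av}; Lemma \ref{product} is an explicit version of his mechanism.

The block has a very large $\ell^2$ norm. To fit it under $m_n$, we use inverse scattering to imitate it, in an energy window of width $1/L$, by a potential of height $O(1/L)$ and length $O(L)$. Denisov \cite{De} also uses widely separated pieces with prescribed, localized reflection coefficients. Finally, the divergence of $\sum m_n^2$ provides enough room to cover the spectrum by such windows infinitely often.

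The finite blocks are built in Section 2. They are assembled in Section 3, which proves both theorems.

\section{Preliminaries}

We write $|E|$ for the Lebesgue measure of a set, and denote elements of $SU(1,1)$ by
\[
K=\begin{pmatrix}\alpha(K)&\beta(K)\\ \overline{\beta(K)}&\overline{\alpha(K)}\end{pmatrix},\quad |\alpha|^2-|\beta|^2=1,
\qquad D(\vphi)=\begin{pmatrix}e^{i\vphi}&0\\0&e^{-i\vphi}\end{pmatrix}.
\]
We have $\|K\|=\|K^{-1}\|=|\alpha|+|\beta|$, that is, $\sinh\log\|K\|=|\beta|$. Hence
\begin{equation}\label{norms}
1+|\beta(K)|\le\|K\|\le1+2|\beta(K)|,\qquad
|\beta(K_1\cdots K_p)|\le\sinh\sum_{j}|\beta(K_j)|.
\end{equation}
For a bounded family $\mathcal T$ of $2\times2$ matrices, put
\[
\gain\mathcal T=\inf_{\xi\in\bbC^2,\ \|\xi\|=1}\ \sup_{T\in\mathcal T}\|T\xi\|.
\]
The gain is unchanged by complex conjugation, by multiplying each $T$ on the left by its own unitary matrix, and by multiplying all $T$ on the right by one unitary matrix. It changes by at most $\eta$ if each $T$ changes by at most $\eta$.

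We begin with variation of parameters. Let $a_n\equiv1$ and $x=2\cos\theta$, $\theta\in(0,\pi)$. Given a solution $u$ of \eqref{eq}, define $A_n\in\bbC^2$ by
\[
u_j=A_{n,1}e^{ij\theta}+A_{n,2}e^{-ij\theta},\qquad j=n,\ n+1 .
\]
Substitution in \eqref{eq} gives $A_n=(I+b_n\Phi_n(\theta))A_{n-1}$, where
\[
\Phi_n(\theta)=\frac{i}{2\sin\theta}\begin{pmatrix}1&e^{-2in\theta}\\-e^{2in\theta}&-1\end{pmatrix}.
\]
We set
\[
Y^b_n(\theta)=(I+b_n\Phi_n(\theta))\cdots(I+b_1\Phi_1(\theta))\in SU(1,1).
\]
When $b$ has finite support, $Y^b(\theta)$ denotes the final value of this product. Note that
\begin{equation}\label{symm}
\Phi_{n+t}(\theta)=D(-t\theta)\Phi_n(\theta)D(t\theta),\qquad \Phi_n(\pi-\theta)=-\overline{\Phi_n(\theta)} .
\end{equation}
The size of $A_n$ is that of $\vec u_n=(u_{n+1},u_n)$ in a norm adapted to $\theta$:
\begin{equation}\label{adapted}
\|\vec u_n\|_\theta^2:=|u_{n+1}|^2+|u_n|^2-2\cos\theta\,\mathrm{Re}(u_{n+1}\overline{u_n})=2\sin^2\theta\,\|A_n\|^2 .
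\end{equation}

Oscillating terms will be discarded by the following standard estimate.

\begin{lemma}\label{compare}
Let $B_n,B'_n$ be matrices with $\sum\|B_n\|\le c$ and $\sum\|B_n'\|\le c$. Suppose $F_n=\sum_{j\le n}(B_j-B'_j)$ satisfies $\|F_n\|\le\eta$ for all $n$. Then, for all $n$,
\[
\|(I+B_n)\cdots(I+B_1)-(I+B'_n)\cdots(I+B'_1)\|\le(1+2c)e^{2c}\eta .
\]
\end{lemma}

\begin{proof}
Put $G_j=(I+B_n)\cdots(I+B_{j+1})$ and $H_j=(I+B'_{j-1})\cdots(I+B'_1)$. Both have norm at most $e^c$. The difference of the products is
\[
\sum_{j=1}^nG_j(F_j-F_{j-1})H_j=F_nH_n+\sum_{j=1}^{n-1}G_{j+1}(B_{j+1}F_j-F_jB'_j)H_j .\qedhere
\]
\end{proof}

We also need a continuous analog of $Y^b_n$. For a complex Schwartz function $Q$ and $k\in\bbR$, let $Z_Q(s,k)\in SU(1,1)$ solve the Dirac system
\begin{equation}\label{dirac}
\partial_sZ_Q=\begin{pmatrix}0&Q(s)e^{-2iks}\\ \overline{Q(s)}e^{2iks}&0\end{pmatrix}Z_Q,\qquad Z_Q(-\infty,k)=I,
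\end{equation}
and let $S_Q(k)=Z_Q(+\infty,k)$. By Gronwall's inequality, $L^1$ convergence of $Q$ implies uniform convergence of $S_Q$. Translation acts by
\begin{equation}\label{shift}
Z_{Q(\cdot-h)}(s,k)=D(-hk)Z_Q(s-h,k)D(hk).
\end{equation}
Since $|\int_{-\infty}^sQ(t)e^{-2ikt}dt|\le\|Q'\|_1/|k|$, Lemma \ref{compare} applied to the Euler approximations of \eqref{dirac} gives
\begin{equation}\label{tail}
|\beta(S_Q(k))|\le(1+2\|Q\|_1)e^{2\|Q\|_1}\frac{\|Q'\|_1}{|k|}.
\end{equation}
We use two classical facts from inverse scattering for \eqref{dirac}, which is the self-adjoint Zakharov--Shabat system (see \cite[Part One, Chapters I and II]{FT} and \cite{BC}).
\begin{enumerate}
\item[(S1)] Every Schwartz function equals $\beta(S_Q(\cdot))$ for some Schwartz function $Q$.
\item[(S2)] The function $\alpha(S_Q(\cdot))$ is smooth and is determined by the function $|\beta(S_Q(\cdot))|$.
\end{enumerate}

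Next we treat the random walk. Let $\bbT=\bbR/\pi\bbZ$, with its Haar probability measure. Fix $0<\tau\le1/8$ and $\Lambda>0$. For an integer $r\ge1$ put $v=\tau^2/r$, and for $(\Theta_1,\dots,\Theta_r)\in\bbT^r$ define
\begin{equation}\label{walk}
y_0=1,\qquad y_j=\big(y_{j-1}^2-2vy_{j-1}\cot\Theta_j-v^2\big)^{1/2}.
\end{equation}
Let $\mathcal O\subset\bbT^r$ be the open set on which all $\sin\Theta_j$ are nonzero, all the radicands in \eqref{walk} are positive, and
\begin{equation}\label{O}
\max_{j\le r}|y_j-1|<2\tau,\qquad \sum_{j=1}^r\Big|\log\frac{y_j}{y_{j-1}}\Big|>\Lambda,\qquad|\sin\Theta_r|>\tau .
\end{equation}

\begin{lemma}\label{cauchy}
If $r$ is large enough, $\mathcal O$ has probability at least $1-5\tau$.
\end{lemma}

\begin{proof}
The variables $X_j=v\cot\Theta_j$ are independent Cauchy variables of scale $v$, so $\mathbb P(|X_j|>t)\le2v/(\pi t)$. Their sum is Cauchy of scale $\tau^2$. By L\'evy's inequality,
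\[
\mathbb P\Big(\max_{j\le r}|X_1+\dots+X_j|>\tau\Big)\le\frac{4\tau}\pi .
\]
Also $\bbE\min(X_j^2,\tau^2)\le4v\tau/\pi$, so Markov's inequality gives $\mathbb P(\sum X_j^2>\tau^2)\le4\tau/\pi$. Assume that neither event occurs. Then $d_j=X_j^2+v^2$ satisfies $\sum d_j\le2\tau^2$.

The recursion reads $y_j^2=(y_{j-1}-X_j)^2-d_j$. We claim that the right side is positive and that
\begin{equation}\label{step}
y_j=y_{j-1}-X_j-e_j,\qquad0\le e_j\le2d_j .
\end{equation}
If this holds for all earlier indices, then $z=y_{j-1}-X_j\ge1-\tau-4\tau^2>1/2$. Thus $z^2>d_j$, and $z-y_j=d_j/(z+y_j)\le2d_j$, which proves the claim.

By \eqref{step}, $|y_j-1|\le\tau+4\tau^2<2\tau$. In particular $3/4<y_j<5/4$, and
\[
\frac54\sum_{j=1}^r\Big|\log\frac{y_j}{y_{j-1}}\Big|\ge\sum_{j=1}^r|y_j-y_{j-1}|\ge\frac{\tau^2}r\sum_{j=1}^r|\cot\Theta_j|-4\tau^2 .
\]
Since $\bbE|\cot\Theta_1|=\infty$, the right side tends to infinity in probability as $r\to\infty$. For large $r$ it exceeds $5\Lambda/4$ with probability at least $1-\tau$. Finally, $\mathbb P(|\sin\Theta_r|\le\tau)\le\tau$, and $8/\pi+2<5$.
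\end{proof}

The following lemma contains the sparse induction.

\begin{lemma}\label{product}
Let $0<\eps<1$. There are $K_0,\dots,K_P\in SU(1,1)$ and a set $E\subset(0,\pi)$ with $|E|>(1-\eps)\pi$ such that the products
\[
T_n(\vphi)=K_nD(\vphi)K_{n-1}\cdots K_1D(\vphi)K_0
\]
satisfy
\begin{equation}\label{good}
|\beta(T_P(\vphi))|<\eps,\qquad\gain\{T_n(\vphi)\}_{0\le n\le P}>1/\eps,\qquad\vphi\in E+\pi\bbZ .
\end{equation}
\end{lemma}

\begin{proof}
Since $D(\vphi+\pi)=-D(\vphi)$, we may take $\vphi\in(0,\pi)$. A fixed unitary conjugation identifies $SU(1,1)$ with $SL(2,\bbR)$ and $D(\vphi)$ with the rotation $R_\vphi$. We work in $SL(2,\bbR)$.

Put $\tau=\eps/8$, choose $\Lambda$ so that $\tau e^{\Lambda/2-1}>26/\eps$, and take $r$ and $v$ from Lemma \ref{cauchy}. For positive integers $q_1,\dots,q_r$, to be chosen in turn, define
\begin{equation}\label{words}
U=\begin{pmatrix}1&v\\0&1\end{pmatrix},\qquad M_0=R_\vphi,\qquad M_j=UM_{j-1}^{q_j}U .
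\end{equation}
Let $\Omega_j$ be the open set of $\vphi\in(0,\pi)$ for which $|\tr M_i|<2$ for all $i\le j$.

\emph{Step 1: the fixed points.} We claim that on $\Omega_j$
\begin{equation}\label{form}
M_j=\begin{pmatrix}\cos\psi_j&-y_j\sin\psi_j\\ y_j^{-1}\sin\psi_j&\cos\psi_j\end{pmatrix}
\end{equation}
for an angle $\psi_j$, where $y_j$ is given by \eqref{walk} with $\Theta_j=q_j\psi_{j-1}$. This holds for $j=0$ with $\psi_0=\vphi$. Assume it for $j-1$, and write $y=y_{j-1}$, $c=\cos\Theta_j$, $s=\sin\Theta_j$. On $\Omega_{j-1}$,
\[
M_j=\begin{pmatrix}c+vs/y&-ys+2vc+v^2s/y\\ s/y&c+vs/y\end{pmatrix}.
\]
The determinant is $1$, so $|\tr M_j|<2$ exactly when the off-diagonal entries have a negative product. This means that $s\ne0$ and the radicand in \eqref{walk} is positive. In that case \eqref{form} holds, with
\begin{equation}\label{sines}
y_j^{-1}\sin\psi_j=y_{j-1}^{-1}\sin\Theta_j .
\end{equation}
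Thus $M_j$ acts on the upper half-plane as a hyperbolic rotation about $iy_j$, through the angle $2\psi_j$ up to orientation.

\emph{Step 2: the choice of $q_j$.} Suppose $q_1,\dots,q_{j-1}$ are fixed. The function $\tr M_{j-1}$ is a nonconstant trigonometric polynomial in $\vphi$. Indeed, in $SU(1,1)$ it has the form $\tr(K'_pD(\vphi)\cdots K'_1D(\vphi))$ with $p\ge1$, and the coefficient of $e^{ip\vphi}$ is $\prod\alpha(K_n')\neq0$. So $\psi_{j-1}$ is real analytic on $\Omega_{j-1}$, and its derivative has finitely many zeros. By the Riemann--Lebesgue lemma, the image of Lebesgue measure under $\vphi\mapsto(\vphi,q\psi_{j-1}(\vphi))$ converges weakly, as $q\to\infty$, to the product of Lebesgue and Haar measure on $\Omega_{j-1}\times\bbT$.

Let $f_j(\Theta_1,\dots,\Theta_j)$ be the integral of the indicator of $\mathcal O$ over the remaining $r-j$ variables. It is lower semicontinuous, because $\mathcal O$ is open. Put
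\[
\kappa_j=\frac1\pi\int_{\Omega_j}f_j(\Theta_1(\vphi),\dots,\Theta_j(\vphi))\,d\vphi ,
\]
so that $\kappa_0\ge1-5\tau$. By Step 1 the integrand vanishes on $\Omega_{j-1}\setminus\Omega_j$, so we may integrate over $\Omega_{j-1}$ instead. Weak convergence now gives $\liminf_{q_j\to\infty}\kappa_j\ge\kappa_{j-1}$. Moreover, $\psi_{j-1}/\pi$ is irrational almost everywhere. We can therefore fix $q_j$ so large that
\begin{enumerate}
\item[(a)] $\kappa_j\ge\kappa_{j-1}-\tau/r$;
\item[(b)] for $\vphi\in\Omega_{j-1}$ outside a set of measure $\pi\tau/r$, the angles $2l\psi_{j-1}$, $0\le l<q_j$, meet every arc of length $1/(2r)$ in $\bbR/2\pi\bbZ$.
\end{enumerate}
Let $E$ be the set of $\vphi\in\Omega_r$ for which $(\Theta_1,\dots,\Theta_r)\in\mathcal O$ and which avoid the $r$ exceptional sets in (b). Then $|E|\ge(1-7\tau)\pi$. From now on $\vphi\in E$.

\emph{Step 3: growth.} Regard $M_j$ as the word in the letters $U$ and $R_\vphi$ given by \eqref{words}. By a \emph{partial product} of a word we mean the product of any number, possibly zero, of its rightmost letters. Let $d$ be the hyperbolic distance, of curvature $-1$. Let $\Gamma_j$ be the maximum of $d(T(iy_j),i)$ over the partial products $T$ of $M_j$.

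Take $T$ attaining $\Gamma_{j-1}$. The matrices $TM_{j-1}^lU$, $0\le l<q_j$, are partial products of $M_j$. They send $iy_j$ to points of the hyperbolic circle with center $T(iy_{j-1})$ and radius
\[
\rho_j=d(iy_j+v,iy_{j-1}),\qquad\Big|\log\frac{y_j}{y_{j-1}}\Big|\le\rho_j\le1 .
\]
One point of this circle is at distance $\Gamma_{j-1}+\rho_j$ from $i$. By (b), one of our points lies within $(\sinh\rho_j)/(2r)\le1/r$ of it. Hence $\Gamma_j\ge\Gamma_{j-1}+\rho_j-1/r$, and \eqref{O} gives $\Gamma_r\ge\Lambda-1$. Since $d(iy_r,i)\le1$ and $d(T(i),i)=2\log\|T\|$, some partial product $T$ of $M_r$ satisfies
\begin{equation}\label{big}
\|T\|\ge e^{\Lambda/2-1}.
\end{equation}

\emph{Step 4: conclusion.} Write the word $M_r^2$ as $K_PR_\vphi\cdots K_1R_\vphi K_0$, where each $K_n$ is a power $U^p$ with $0\le p\le2r$. The $K_n$ do not depend on $\vphi$. By \eqref{form}, every power of $M_r$ has norm at most $\max(y_r,y_r^{-1})\le1+3\tau$. Together with \eqref{norms}, this proves the first inequality in \eqref{good}.

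Let $\xi\in\bbR^2$ be a unit vector. By \eqref{form}, \eqref{sines} and \eqref{O},
\[
|\det(\xi,M_r\xi)|=\frac{|\sin\Theta_r|}{y_{r-1}}\,(\xi_1^2+y_r^2\xi_2^2)\ge\frac\tau3 .
\]
As $\|M_r\|\le2$, every real unit vector equals $c_1\xi+c_2M_r\xi$ with $|c_1|+|c_2|\le9/\tau$. Therefore, with $T$ as in \eqref{big},
\[
\max(\|T\xi\|,\|TM_r\xi\|)\ge\tau\|T\|/9 .
\]
Both $T$ and $TM_r$ are partial products of $M_r^2$. Each becomes one of the $T_n(\vphi)$ after left multiplication by some $U^p$ with $0\le p\le2r$, and $\|U^{-p}\|\le1+2\tau^2\le2$. Finally, the real or the imaginary part of a complex unit vector has norm at least $1/\sqrt2$. So the gain is at least $\tau e^{\Lambda/2-1}/(18\sqrt2)>1/\eps$.
\end{proof}

We now confine the effect of this product to a bounded set of energies.

\begin{lemma}\label{block}
Let $0<\eps<1$. There are $Q\in C_c^\infty((0,\infty))$ and a set $\mathcal K\subset(0,1)$ with $|\mathcal K|>1-\eps$ such that
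\[
\int_\bbR\min\big(1,|\beta(S_Q(k))|^2\big)\,dk<\eps,\qquad
\gain\{Z_Q(s,k)\}_{s\in\bbR}>2/\eps\quad(k\in\mathcal K).
\]
\end{lemma}

\begin{proof}
Take $K_0,\dots,K_P$ and $E$ from Lemma \ref{product}, with $\eps/4$ in place of $\eps$. Let $\chi\in C_c^\infty((0,1))$ equal $1$ on an interval $J$ with $|J|>1-\eps/4$. Let $\alpha_n(k)$ be the function that (S1) and (S2) associate with the modulus $|\chi(k)\beta(K_n)|$. It is smooth and has no zeros, so it has a smooth argument. Define
\[
\omega_0=0,\qquad\omega_{n+1}(k)=\omega_n(k)+\arg\alpha_n(k)-\arg\alpha(K_n).
\]
By (S1) there are Schwartz functions $Q_n$ such that $S_n=S_{Q_n}$ has
\[
\beta(S_n)=\chi\,\beta(K_n)\,e^{i(\omega_n+\omega_{n+1})}.
\]
By (S2), $\alpha(S_n)=\alpha_n$. On $J$ we have $|\alpha_n|=|\alpha(K_n)|$, and therefore
\begin{equation}\label{match}
S_n=D(\omega_{n+1})K_nD(-\omega_n)\ \text{ on }J,\qquad\beta(S_n)=0\ \text{ outside }(0,1).
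\end{equation}

Fix $\chi_0\in C_c^\infty((-\frac12,\frac12))$ equal to $1$ near $0$. For $h\ge1$ put
\[
Q_n^h(s)=\chi_0(s/h)Q_n(s),\qquad S_n^h=S_{Q_n^h},\qquad Q(s)=\sum_{n=0}^PQ_n^h(s-nh).
\]
As $h\to\infty$, $S_n^h\to S_n$ uniformly on $\bbR$. By \eqref{tail}, $|\beta(S_n^h(k))|\le C/(1+|k|)$ with $C$ independent of $h$. The summands of $Q$ have disjoint supports, so \eqref{shift} gives
\begin{equation}\label{chain}
Z_Q(nh+\tfrac h2,k)=D(-nhk)\,S_n^hD(hk)S_{n-1}^h\cdots D(hk)S_0^h .
\end{equation}
For $n=P$ this is $S_Q(k)$.

By \eqref{match}, the right side of \eqref{chain} equals $D(\omega_{n+1}-nhk)T_n(hk)+o(1)$, uniformly on $J$. Let $\mathcal K=\{k\in J:hk\in E+\pi\bbZ\}$. Then $|\mathcal K|\to|J||E|/\pi>1-\eps/2$. For $k\in\mathcal K$, \eqref{good} shows that the gain is at least $4/\eps-o(1)$ and that $|\beta(S_Q(k))|\le\eps/4+o(1)$.

Outside $(0,1)$, \eqref{norms} and \eqref{chain} give $|\beta(S_Q)|\le\sinh\sum_n|\beta(S_n^h)|$. This tends to zero pointwise and is bounded by $C'/(1+|k|)$, so it tends to zero in $L^2(\bbR\setminus(0,1))$. The integral in the statement is thus at most $\eps/2+\eps^2/16+o(1)$.

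Fix a large $h$, and translate $Q$ into $(0,\infty)$. By \eqref{shift}, the translation affects neither $|\beta(S_Q)|$ nor the gain.
\end{proof}

To return to \eqref{eq}, we use a resonant modulation of Wigner--von Neumann type.

\begin{lemma}\label{window}
Let $0<\eta<1/10$ and $I_\eta=[\eta,\pi-\eta]$. There are positive integers $H,X,L_0$ and a set $\mathcal K\subset(0,1)$, $|\mathcal K|>1-\eta$, with the following property. For every integer $L\ge L_0$ and every $\theta_0\in[2\eta,\frac\pi2-\eta]$ there is a real sequence $W$, supported in $[1,XL]$, such that $\|W\|_\infty\le H/L$,
\begin{equation}\label{loss}
\int_{I_\eta}\min\big(1,|\beta(Y^W(\theta))|^2\big)\,d\theta\le\frac{3\eta}L,
\end{equation}
and $\gain\{Y_n^W(\theta)\}_n>1/\eta$ whenever $\theta$ or $\pi-\theta$ lies in $\theta_0+L^{-1}\mathcal K$.
\end{lemma}

\begin{proof}
Take $Q$ and $\mathcal K$ from Lemma \ref{block} with $\eps=\eta$. Choose $X$ with $\operatorname{supp}Q\subset(0,X)$ and $H\ge4\|Q\|_\infty$, and put
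\[
W_n=\frac{4\sin\theta_0}L\,\mathrm{Im}\big(Q(n/L)e^{2in\theta_0}\big).
\]
All constants below are independent of $L$ and $\theta_0$. For $\theta\in I_\eta$ we have $\sum\|W_n\Phi_n(\theta)\|\le HX/\sin\eta$. The top row of $W_n\Phi_n(\theta)$ is
\begin{equation}\label{entries}
\begin{split}
(W_n\Phi_n)_{11}&=\frac{\sin\theta_0}{L\sin\theta}\Big(Q(n/L)e^{2in\theta_0}-\overline{Q(n/L)}e^{-2in\theta_0}\Big),\\
(W_n\Phi_n)_{12}&=\frac{\sin\theta_0}{L\sin\theta}\Big(Q(n/L)e^{-2in(\theta-\theta_0)}-\overline{Q(n/L)}e^{-2in(\theta+\theta_0)}\Big),
\end{split}
\end{equation}
and the other two entries are the complex conjugates of these. Summation by parts gives, for every $N$,
\begin{equation}\label{abel}
\Big|\sum_{n\le N}Q(n/L)e^{2in\omega}\Big|\le\frac{2\|Q'\|_1}{|\sin\omega|}.
\end{equation}
By \eqref{entries}, \eqref{abel} and Lemma \ref{compare} with $B'_n=0$,
\[
|\beta(Y^W(\theta))|\le\frac{C}{L\dist(\theta,\{\theta_0,\pi-\theta_0\})},\qquad\theta\in I_\eta .
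\]
Fix $R\ge1$ with $4C^2/R\le\eta$. The points at distance more than $R/L$ from $\{\theta_0,\pi-\theta_0\}$ then contribute at most $\eta/L$ to \eqref{loss}.

Now let $\theta=\theta_0+k/L$ with $|k|\le R$ and $L\ge R/\eta$. Then $\sin\theta_0/\sin\theta=1+O(1/L)$, and $\sin\theta_0$ and $\sin(\theta+\theta_0)$ are bounded away from zero. Let $B_n'$ be $L^{-1}$ times the coefficient matrix of \eqref{dirac} at $s=n/L$. By \eqref{entries} and \eqref{abel}, the partial sums of $W_n\Phi_n(\theta)-B'_n$ are $O(1/L)$. The products of the matrices $I+B_n'$ are the Euler approximations of \eqref{dirac}. Hence Lemma \ref{compare} gives
\begin{equation}\label{limit}
\sup_n\|Y_n^W(\theta_0+k/L)-Z_Q(n/L,k)\|\to0\qquad(L\to\infty),
\end{equation}
uniformly in $|k|\le R$ and $\theta_0$.

By \eqref{symm}, $Y_n^W(\pi-\theta)=\overline{Y_n^{-W}(\theta)}$. So \eqref{limit} also holds at $\pi-\theta_0-k/L$, with $Z_Q$ replaced by the complex conjugate of $Z_{-Q}=D(-\frac\pi2)Z_QD(\frac\pi2)$. This replacement changes neither $|\beta|$ nor the gain.

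Since $Z_Q$ is Lipschitz in $s$, uniformly in $k$, the assertion about the gain follows from Lemma \ref{block} for large $L$. The same lemma shows that, for large $L$, each of the two remaining intervals contributes at most $\eta/L$ to \eqref{loss}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{weight}}

Let $\{m_n\}$ be as in Theorem \ref{main}. For Theorem \ref{weight}, any such sequence will do. We first cover the spectrum once by windows. As in \cite{KLS,Pe}, oscillation of the phases between the pieces makes their reflection coefficients add in the square mean. We produce this oscillation by averaging over the positions of the pieces.

\begin{lemma}\label{sweep}
Let $\eps>0$ and $N\ge1$. There are a real sequence $V$, with finite support in $(N,\infty)$ and $|V_n|\le\min(m_n,\eps)$, and a set $G\subset(0,\pi)$ with $|G|>\pi-\eps$, such that
\[
\|Y^V(\theta)\|<1+\eps,\qquad\gain\{Y^V_n(\theta)\}_n>1/\eps,\qquad\theta\in G .
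\]
\end{lemma}

\begin{proof}
Let $0<\eta<1/36$, and take $H,X,L_0,\mathcal K$ from Lemma \ref{window}. Increase $L_0$ so that $H/L_0\le\eps$ and $L_0\ge2/(\eta\sin^2\eta)$.

\emph{Step 1: finding room.} We claim that there are disjoint intervals
\[
\Delta_j=(s_j,s_j+(X+1)L_j],\qquad N\le s_1<s_2<\cdots,
\]
with integers $s_j$ and $L_j\ge L_0$, such that
\begin{equation}\label{room}
H/L_j\le m_n\ \text{ for }n\in\Delta_j,\qquad\sum_j1/L_j=\infty .
\end{equation}
Put $L(i)=\max(L_0,\lceil H/m_{2^i}\rceil)$. Monotonicity gives $\sum_i2^im_{2^i}^2=\infty$, and hence $\sum_i2^iL(i)^{-2}=\infty$. The terms with $L(i)>2^{3i/4}$ have a finite sum, and we discard those $i$. For each remaining large $i$, the interval $(2^{i-1},2^i]$ contains at least $2^{i-2}/((X+1)L(i))$ disjoint intervals of length $(X+1)L(i)$. On them $m_n\ge m_{2^i}\ge H/L(i)$. Listing all these intervals in order proves the claim.

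\emph{Step 2: covering the energies.} Put $\theta_1=2\eta$ and $\theta_{j+1}=\theta_j+1/L_j$. By \eqref{room} there is a last index $J$ with $\theta_J\le\frac\pi2-\eta$. The windows $[\theta_j,\theta_{j+1})$, $j\le J$, lie in $(0,\frac\pi2)$ and cover $[2\eta,\frac\pi2-\eta]$. In particular, $\sum_{j\le J}1/L_j\le\pi/2$.

Let $W^j$ be given by Lemma \ref{window} for $L_j$ and $\theta_j$, and write $\beta_j(\theta)=\beta(Y^{W^j}(\theta))$. By \eqref{loss},
\[
\int_{I_\eta}\sum_{j\le J}\min(1,|\beta_j|^2)\,d\theta\le5\eta .
\]
So for all $\theta\in I_\eta$ outside a set of measure at most $5\sqrt\eta$,
\begin{equation}\label{squares}
\sum_{j\le J}|\beta_j(\theta)|^2<\sqrt\eta .
\end{equation}
Let $G_0$ be the set of $\theta\in I_\eta$ that satisfy \eqref{squares} and for which $\theta$ or $\pi-\theta$ lies in $\theta_j+L_j^{-1}\mathcal K$ for some $j=j(\theta)\le J$. Then $|G_0|\ge\pi-C\sqrt\eta$, with $C$ an absolute constant.

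\emph{Step 3: choosing the positions.} Let $t_j$ be independent and uniformly distributed on $\{1,\dots,L_j\}$, and put
\[
V_n=\sum_{j\le J}W^j_{n-s_j-t_j}.
\]
The $j$th summand is supported in $\Delta_j$, so $|V_n|\le\min(m_n,\eps)$. Let $\Pi_0=I$, and let $\Pi_j$ be the value of $Y^V_n(\theta)$ at the right endpoint of $\Delta_j$. By \eqref{symm},
\begin{equation}\label{rec}
\Pi_j=D(-(s_j+t_j)\theta)\,Y^{W^j}(\theta)\,D((s_j+t_j)\theta)\,\Pi_{j-1}.
\end{equation}
Write $\sigma_j=|\alpha(\Pi_j)|^2+|\beta(\Pi_j)|^2=1+2|\beta(\Pi_j)|^2$. Multiplying out \eqref{rec}, we get
\[
\sigma_j=(1+2|\beta_j|^2)\,\sigma_{j-1}+\mathrm{Re}\big(\zeta_je^{-2it_j\theta}\big),
\]
where $\zeta_j$ and $\sigma_{j-1}$ are independent of $t_j$. For $\theta\in G_0$ we have $|\beta_j|\le1$, and so
\[
|\zeta_j|=4|\beta_j|\sqrt{1+|\beta_j|^2}\;|\alpha(\Pi_{j-1})\beta(\Pi_{j-1})|\le3|\beta_j|\,\sigma_{j-1}.
\]
Also $|\bbE e^{-2it_j\theta}|\le\nu_j:=(L_j\sin\eta)^{-1}$, and $\sum_{j\le J}\nu_j^2\le\eta$ by the choice of $L_0$. It follows that
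\[
\bbE\sigma_j\le(1+2|\beta_j|^2+3|\beta_j|\nu_j)\,\bbE\sigma_{j-1}\le e^{4|\beta_j|^2+2\nu_j^2}\,\bbE\sigma_{j-1}.
\]
By \eqref{squares}, $\bbE\sigma_j\le e^{6\sqrt\eta}\le1+12\sqrt\eta$. Thus $\bbE|\beta(\Pi_j)|^2\le6\sqrt\eta$ for all $j\le J$ and $\theta\in G_0$.

By Markov's inequality, for each $\theta\in G_0$ the bounds
\begin{equation}\label{two}
|\beta(\Pi_{j(\theta)-1})|<\eta^{1/8},\qquad|\beta(\Pi_J)|<\eta^{1/8}
\end{equation}
both hold with probability at least $1-12\eta^{1/4}$. By Fubini's theorem we can fix $t_1,\dots,t_J$ so that \eqref{two} holds on a set $G\subset G_0$ with $|G_0\setminus G|\le12\pi\eta^{1/4}$.

Let $\theta\in G$ and $j=j(\theta)$. By \eqref{norms}, $\|Y^V(\theta)\|\le1+2\eta^{1/8}$ and $\|\Pi_{j-1}^{-1}\|\le3$. On $\Delta_j$, the matrices $Y_n^V(\theta)$ run through the matrices $Y_n^{W^j}(\theta)$, conjugated by one diagonal unitary and multiplied on the right by $\Pi_{j-1}$. Their gain is therefore at least $1/(3\eta)$. It remains to take $\eta$ small enough.
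\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{weight}]
Let $N_1=1$. Given $N_\ell$, take $V^\ell$ and $G_\ell$ from Lemma \ref{sweep} with $\eps=2^{-\ell}$ and $N=N_\ell$. Then choose $N_{\ell+1}>N_\ell$ to the right of the support of $V^\ell$. Put $c_\ell=1$ for Theorem \ref{main} and $c_\ell=1-2^{-\ell}$ for Theorem \ref{weight}, and define
\[
a_n=c_\ell,\qquad b_n=c_\ell V_n^\ell,\qquad N_\ell\le n<N_{\ell+1}.
\]
Then $|b_n|\le m_n$, $b_n\to0$ and $b_{N_\ell}=0$. At the end we shall modify $b_1$.

For $x\in(-2,2)$ and large $\ell$, define $\vartheta_\ell\in(0,\pi)$ by $x=2c_\ell\cos\vartheta_\ell$. The set of $x$ for which $\vartheta_\ell$ is defined and is not in $G_\ell$ has measure at most $2^{1-\ell}$. By the Borel--Cantelli lemma, almost every $x\in(-2,2)$ has $\vartheta_\ell\in G_\ell$ for all large $\ell$. Fix such an $x$; the constants below may depend on it. For large $\ell$, the norms $\|\cdot\|_{\vartheta_\ell}$ of \eqref{adapted} are uniformly equivalent to the Euclidean norm, and two consecutive ones differ by a factor $1+O(2^{-\ell})$.

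Let $u$ be a nonzero solution of \eqref{eq}, and put $R_\ell=\|\vec u_{N_\ell}\|_{\vartheta_\ell}>0$. For $N_\ell<n<N_{\ell+1}$, \eqref{eq} is the Schr\"odinger equation with potential $V^\ell$ at the energy $2\cos\vartheta_\ell$. By Lemma \ref{sweep} and \eqref{adapted},
\begin{equation}\label{across}
\max_{N_\ell\le n<N_{\ell+1}}\|\vec u_n\|_{\vartheta_\ell}\ge2^\ell R_\ell,\qquad
\|\vec u_{N_{\ell+1}-1}\|_{\vartheta_\ell}=(1+O(2^{-\ell}))R_\ell .
\end{equation}
At $n=N_{\ell+1}$ the equation reads $u_{n+1}=(xu_n-c_\ell u_{n-1})/c_{\ell+1}$. The matrix of this step differs by $O(2^{-\ell})$ from that of the free step at the energy $2\cos\vartheta_\ell$, which preserves $\|\cdot\|_{\vartheta_\ell}$. Hence $R_{\ell+1}=(1+O(2^{-\ell}))R_\ell$, and $R_\ell$ has a finite positive limit. The first relation in \eqref{across} now shows that $u$ is unbounded.

We turn to the measure. Taking $u_n=p_{n-1}(x)$, we have also shown that
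\[
g(x)=\sup_\ell\big(p_{N_\ell}(x)^2+p_{N_\ell-1}(x)^2\big)<\infty\quad\text{for almost every }x\in(-2,2).
\]
Carmona's formula \cite{Ca}, in the form given in \cite{Si1}, says that the probability measures
\[
\frac{dx}{\pi\big(a_n^2p_n(x)^2+p_{n-1}(x)^2\big)}
\]
converge weakly to $\mu$. Since $a_n\le1$, every compact set $S\subset\{g\le C\}$ satisfies $\mu(S)\ge|S|/(\pi C)$. It follows that $w>0$ almost everywhere on $[-2,2]$.

It remains to remove any singular part. Let $\mu_\lambda$ be the measure obtained by changing $b_1$ from $0$ to $\lambda$. This does not affect \eqref{eq} for $n\ge2$, so all nonzero solutions are still unbounded for almost every $x\in[-2,2]$. Let $\Sigma$ be the set of $x$ at which $\int(t-x-i0)^{-1}d\mu(t)$ exists, is finite and has positive imaginary part. We use three facts on rank one perturbations \cite[Chapters 11 and 12]{Si2}: the absolutely continuous parts of the $\mu_\lambda$ are mutually equivalent, their singular parts give no weight to $\Sigma$, and $\int\mu_\lambda(S)\,d\lambda=|S|$ for every Borel set $S$.

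The set $[-2,2]\setminus\Sigma$ has Lebesgue measure zero, so it is $\mu_\lambda$-null for almost every $\lambda$. Fix such a $\lambda$ in $(0,\min(m_1,1))$. Then $\mu_\lambda$ is purely absolutely continuous on $[-2,2]$, with a density that is positive almost everywhere there. With $c_\ell=1$, this proves Theorem \ref{main}.

With $c_\ell=1-2^{-\ell}$, the first row of the Jacobi matrix has sum at most $3/2$. For $n\ge2$ with $N_\ell\le n<N_{\ell+1}$,
\[
a_{n-1}+|b_n|+a_n\le(1-2^{-\ell})(2+2^{-\ell})\le2 .
\]
The matrix therefore has norm at most $2$, and $\mu_\lambda$ is supported in $[-2,2]$. Its density is the weight required in Theorem \ref{weight}.
\end{proof}

\end{document}
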